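\documentclass[oneside,a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Dom}{\mathsf{Dom}}
\DeclareMathOperator{\sppt}{sppt}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[The Strong Huygens' Principle without Smoothness]{The Strong Huygens' Principle for Measurable Coefficients and on Metric Measure Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 35L10, 30L99; Secondary: 31C25, 35K08}
\keywords{Huygens' principle, Hadamard's conjecture, lacunas, measurable coefficients, Dirichlet spaces.}

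\begin{abstract}
We prove that if waves have a trailing edge on an Ahlfors regular Dirichlet space with a Poincar\'e inequality, then the space is Euclidean of odd dimension. If the trailing edge is only assumed locally, then the space is locally a smooth weighted Riemannian manifold on which Huygens' principle holds. As an application, Hadamard's conjecture holds in every dimension for wave equations on $\R^n$ with real, bounded, measurable, uniformly elliptic coefficients.
\end{abstract}

\maketitle

\section{Introduction}
Let $L=-a\Div A\nabla$ on $\R^n$, where the function $a$ and the symmetric matrix $A$ are real, bounded, measurable and uniformly positive. Solutions of $\partial_t^2u+Lu=0$ have a leading edge: the kernel of $\cos(t\sqrt L)$ vanishes for $|x-y|>Ct$. This is the weak Huygens' principle. It needs no smoothness, and it extends to metric measure spaces; see Sikora~\cite{Sik} and McIntosh and Morris~\cite{MM}.

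The strong Huygens' principle asserts that the kernel also vanishes inside the light cone, as it does for the Laplacian when $n$ is odd. The statement known as Hadamard's conjecture is that this only happens for equations that can be transformed into the ordinary wave equation. Mathisson~\cite{Mat} proved it for a constant principal part in three space dimensions. In general it is false, with counterexamples due to Stellmacher~\cite{Ste}, G\"unther and many others; see~\cite{Gun,BSW,CFV}. That theory is built on Hadamard's parametrix, which is unavailable for rough coefficients.

Our aim is to determine when the strong principle holds in the generality of the weak one. We only assume that there is a \emph{lacuna}, that is, some cone, however narrow, in which the kernel vanishes. On $\R^n$ the answer is as follows.

\begin{theorem}\label{thm:Rn}
For $L=-a\Div A\nabla$ as above, the following are equivalent:
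\begin{enumerate}
\item there exists $\beta>0$ such that $\cos(t\sqrt L)f$ vanishes on $B(x,\beta t-r)$ whenever $\sppt(f)\subset B(x,r)$ and $\beta t>r$;
\item $n$ is odd, and there exist a bi-Lipschitz homeomorphism $\Phi$ of $\R^n$ and $c>0$ such that
\[
a^{-1}=c\,|\det D\Phi|\quad\text{and}\quad aA=(D\Phi^{T}D\Phi)^{-1}\quad\text{a.e.},
\]
so that $L(f\circ\Phi)=(-\Delta f)\circ\Phi$.
\end{enumerate}
If they hold, $n\geq3$ and $A$ is scalar, then $a$ and $A$ are constant.
\end{theorem}

The main results are stated in Section~\ref{sec:main} for metric measure spaces, with no curvature assumption and no manifold structure. Theorem~\ref{thm:global} says that a global lacuna forces the space to be Euclidean. Theorem~\ref{thm:local} says that a local lacuna forces it to be smooth, and then fills the whole light cone. The local problem for rough media is thereby reduced to the classical smooth one, which we do not attempt to solve. Lacunas are well understood for constant coefficients~\cite{ABG} and for some explicit singular operators~\cite{Ber}. We know of no earlier result of the present kind for measurable coefficients or metric spaces.

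The closest earlier work concerns heat kernels. Carron and Tewodrose~\cite{CT} showed that a space whose heat kernel is exactly the Euclidean Gaussian is Euclidean. Huang~\cite{Hua} proved flatness and smoothness theorems for $\mathrm{RCD}$ spaces whose heat kernels give isometric immersions. A lacuna gives no formula for the heat kernel. What it does give is that $t^{n/2}p_t(x,y)$ is an entire function of $1/t$ of exponential type.

In Section~\ref{sec:rigidity}, we use the first Taylor coefficient of this function to build a harmonic map into Euclidean space, much as the squared distance is used in~\cite{CT}. The map turns out to be a weak minimal immersion, and Huisken's monotonicity formula~\cite{Hui} then gives flatness; compare Cheng, Li and Yau~\cite{CLY}. The main difficulty is to show that the map is infinitesimally isometric, which means excluding sub-Riemannian and fractal geometry. This is done in Section~\ref{sec:poly}, using all of the Taylor coefficients and iterated tangent spaces, in the spirit of Cheeger~\cite{Che} and Le Donne~\cite{LeD}. Section~\ref{sec:regularity} combines the global theorem with a spectral embedding like that of~\cite{BBG} and with De Giorgi's excess decay, run by scaling as in~\cite{Sim}. Its final bootstrap is similar to that of~\cite{Hua}. Theorem~\ref{thm:Rn} is deduced in Section~\ref{sec:special}.

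\section{Notation}\label{sec:notation}
Throughout, $M$ is a connected, locally compact, separable metrisable space, $\mu$ is a Radon measure of full support, and $\cE$ is a strongly local regular Dirichlet form on $L^2(M,\mu)$. We write $L\geq0$ for the associated operator, $P_t=e^{-tL}$, and $\Gamma$ for the energy measure. The intrinsic metric $d$ is assumed to be complete and to induce the topology. Then $M$ is geodesic, and its closed balls $B(x,r)$ are compact.

Let $n>0$ be real and $0<R\leq\infty$. We call $M$ \emph{$n$-regular up to scale $R$} if, for all balls $B$ of radius $r<R$,
\[
C^{-1}r^n\leq\mu(B)\leq Cr^n,\qquad \int_B|f-f_B|^2\,d\mu\leq Cr^2\int_Bd\Gamma(f)\quad\forall f\in\Dom(\cE).
\]
We say \emph{globally $n$-regular} when $R=\infty$. The following facts about such spaces are known.

\begin{enumerate}
\item[(F1)] (Sturm~\cite{Stu}.) We have $P_t1=1$. There is a continuous heat kernel, and $\theta\in(0,1]$, such that for $t<R^2$,
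\begin{gather*}
ct^{-n/2}e^{-Cd(x,y)^2/t}\leq p_t(x,y)\leq Ct^{-n/2}e^{-cd(x,y)^2/t},\\
|p_t(x,z)-p_t(y,z)|\leq Ct^{-n/2}\big(d(x,y)/\sqrt t\,\big)^\theta .
\end{gather*}
\item[(F2)] (See \cite{KZ} and \cite[Section 2]{CT}.) Energy measures have densities, also written $\Gamma(f,g)$, and these obey the chain rule. If $f,g$ are locally Lipschitz with polynomial growth, then $\Gamma(f,g)$ is locally bounded and is the weak limit as $t\to0$ of
$\frac1{2t}\int(f(y)-f(x))(g(y)-g(x))p_t(x,y)\,d\mu(y)$.
\item[(F3)] (See \cite{Sik}.) The family $\cos(s\sqrt L)$ has propagation speed at most $1$. By strong locality, if $f\in\Dom(\cE)$ equals $1$ on $B(x,r)$, then $\cos(s\sqrt L)f=1$ on $B(x,r-|s|)$.
\item[(F4)] (Colding and Minicozzi~\cite{CM}; see also \cite{Li,CT}.) If $R=\infty$, then the harmonic functions of any fixed polynomial growth form a finite dimensional space. Here we call $f$ \emph{harmonic} when $P_tf=f$ for all $t$.
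\item[(F5)] (Kasue, Kuwae--Shioya; see \cite[Section 1 and Appendix]{CMT}.) Let $x_l\in M$ and $r_l>0$, with $r_l\to0$ if $R<\infty$. A subsequence of the rescalings $(M,x_l,r_l^{-1}d,r_l^{-n}\mu,r_l^2L)$ converges in the pointed measured Gromov--Hausdorff sense to a globally $n$-regular space, and the heat kernels converge locally uniformly. The limit metric is bi-Lipschitz equivalent to the intrinsic metric of the limit.
\end{enumerate}
A limit as in (F5) is called a \emph{weak tangent}. We equip it with the limit metric, so it is geodesic and satisfies (F1) with the original constants. By a diagonal argument, weak tangents of weak tangents, and limits of weak tangents, are weak tangents. We pass to subsequences without comment.

Let $U\subset M$ be open and nonempty. We say that there is a \emph{lacuna on $U$} if, for some $\beta\in(0,1]$ and $T\in(0,\infty]$,
\begin{equation}\label{eq:lacuna}
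1_E\cos(s\sqrt L)1_F=0\quad\text{whenever } E,F\subset U\ \text{ and }\ \beta^{-1}\sup_{E\times F}d<s<T .
\end{equation}
The lacuna is \emph{global} if $U=M$ and $T=\infty$. \emph{Huygens' principle} is the case $\beta=1$. Together with (F3), it says that the wave kernel is supported where $d(x,y)=s$.

\section{The Main Results}\label{sec:main}

\begin{theorem}\label{thm:global}
Suppose that $M$ is globally $n$-regular and has a global lacuna. Then $n$ is an odd integer, and there is an isometry of $M$ onto $\R^n$ that carries $\mu$ to a multiple of Lebesgue measure and $L$ to $-\Delta$.
\end{theorem}

\begin{theorem}\label{thm:local}
Suppose that $M$ is $n$-regular up to some scale and has a lacuna on $U$. Then $n$ is an odd integer and $U$ is a smooth $n$-manifold. It carries a smooth Riemannian metric $g$ and a smooth function $w>0$ such that $d\mu=w\,d\mathrm{vol}_g$ and $L=-w^{-1}\Div_g(w\nabla_g)$ on $U$. Moreover, Huygens' principle holds on a neighbourhood of each point of $U$.
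\end{theorem}

\begin{remark}
Flatness cannot be concluded in Theorem~\ref{thm:local}. The operator $-x_3\Div x_3\nabla$ on the upper half-space in $\R^3$ is conjugate to $-\Delta_{\mathbb H^3}-1$, which satisfies Huygens' principle. Replacing the coefficient $x_3$ by its truncation to $[1,2]$ gives an operator of the class in Theorem~\ref{thm:Rn} with a lacuna on a region of curvature $-1$.
\end{remark}

To state the effect of a lacuna on the heat kernel, set
\[
F_\sigma(x,y):=(4\pi t)^{n/2}p_t(x,y),\qquad\sigma=1/(4t).
\]
We call a globally $n$-regular space \emph{entire} if $F_\sigma=\sum_{j\geq0}h_j\sigma^j$ for all $\sigma>0$, where the $h_j$ are continuous and
\begin{equation}\label{eq:hj}
|h_j(x,y)|\leq C^{j+1}d(x,y)^{2j}/j!\qquad\forall j\geq0 .
\end{equation}
Rescaling by $r$ replaces $h_j$ with $r^{-2j}h_j$. By Vitali's theorem, weak tangents of an entire space are entire with the same constant, and the rescaled $h_j$ converge locally uniformly.

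\begin{lemma}\label{lem:expansion}
Under the hypotheses of either theorem, $n=2m+1$ for an integer $m\geq0$. In Theorem~\ref{thm:global}, $M$ is entire. In Theorem~\ref{thm:local}, after rescaling so that $R,T>2$, we have
\begin{equation}\label{eq:localexp}
F_\sigma(x,y)=\sum_{j\geq-m}h_j(x,y)\sigma^j+O(e^{-\sigma/2})\qquad\forall\sigma\geq1
\end{equation}
for $x,y\in U$ with $d(x,y)<\beta$. Here \eqref{eq:hj} holds, and each $h_j$ is the restriction of the kernel of a Schwartz function of $\sqrt L$.
\end{lemma}

\begin{proof}
If $\ell<R$ and $|\psi(\lambda)|\leq(1+\ell\lambda)^{-n-1}$, then $\psi(\sqrt L)$ has a continuous kernel bounded by $C\ell^{-n}$. To see this, decompose $\psi$ dyadically, write the $k$th piece as $P_tS_kP_t$ with $t=4^{-k}\ell^2$, and use (F1).

For an even Schwartz function $\varphi$, let $W(\varphi)$ be the kernel of $\int_\R\varphi(s)\cos(s\sqrt L)\,ds$. The preceding bound gives
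\begin{equation}\label{eq:W}
|W(\varphi)|\leq C\ell^{1-n}\max_{i\leq n+2}\ell^i\|\varphi^{(i)}\|_\infty\qquad\text{if }\sppt(\varphi)\subset[-2\ell,2\ell].
\end{equation}
By \eqref{eq:lacuna} and continuity, $W(\varphi)(x,y)=0$ when $x,y\in U$ and $\varphi$ is supported in $\{d(x,y)/\beta<|s|<T\}$. Fix an even $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Then
\[
b_k(x,y):=W\big(s^{2k}\chi(s/\ell)\big)(x,y)
\]
does not depend on $\ell$ in the range $d(x,y)/\beta<\ell\leq\frac12\min\{R,T\}$, and $|b_k|\leq C^{k+1}\ell^{2k+1-n}$ for all such $\ell$.

We have $p_t=(\sigma/\pi)^{1/2}W(e^{-\sigma s^2})$. Inserting the cut-off and expanding the exponential gives
\[
p_t(x,y)=(\sigma/\pi)^{1/2}\sum_{k\geq0}\frac{(-\sigma)^k}{k!}b_k(x,y)+\text{error}.
\]
The error is zero in the global case. In the local case we take $\ell=1$, and the error is $O(e^{-\sigma/2})$. Letting $\ell\to0$ shows that $b_k(x,x)=0$ when $2k+1>n$. The lower bound $p_t(x,x)\geq ct^{-n/2}$ therefore forces $n=2m+1$.

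Set $h_j:=\pi^m(-1)^{j+m}b_{j+m}/(j+m)!$. Letting $\ell\downarrow d(x,y)/\beta$ gives \eqref{eq:hj}. In the global case, letting $\ell\to\infty$ gives $h_j=0$ for $j<0$.
\end{proof}

\section{Rigidity}\label{sec:rigidity}

Theorem~\ref{thm:global} follows from Lemma~\ref{lem:expansion} and the next result, because a map that preserves the measure and the semigroup also preserves the intrinsic metric.

\begin{theorem}\label{thm:entire}
If $M$ is entire, then $h_0$ is a positive constant, and there is a bi-Lipschitz bijection $\Phi:M\to\R^n$ with $F_\sigma(x,y)=h_0e^{-\sigma|\Phi(x)-\Phi(y)|^2}$ and $\Phi_*\mu=h_0^{-1}dz$.
\end{theorem}

Letting $t\to\infty$ in (F1) shows that $h_0$ is a positive constant. After multiplying $\mu$ and $\cE$ by $h_0$, we assume in this section and the next that $h_0=1$. Then $F_\sigma$ is a positive semidefinite kernel with $F_\sigma(x,x)=1$, so $0<F_\sigma\leq1$.

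The letter $\nu$ always denotes a finitely supported signed measure, with total variation $\|\nu\|$. We write $\nu(f)=\int f\,d\nu$ and $h(\nu,\nu')=\iint h\,d\nu\,d\nu'$.

\begin{lemma}\label{lem:Phi}
Each kernel $h_j$ has finite rank. There is a Lipschitz map $\Phi:M\to\R^N$, with harmonic components and with image contained in no proper affine subspace, such that
\[
-h_1(x,y)=|\Phi(x)-\Phi(y)|^2 .
\]
The matrix $\Pi:=(\Gamma(\Phi_a,\Phi_b))_{a,b}$ satisfies $\tr\Pi=n$ almost everywhere.
\end{lemma}

\begin{proof}
Let $V_j$ be the span of the functions $h_i(\cdot,y)$ with $i\leq j$ and $y\in M$. The semigroup law reads
\[
P_sF_\sigma(\cdot,y)=(1+4s\sigma)^{-n/2}F_{\sigma/(1+4s\sigma)}(\cdot,y).
\]
For small $\sigma$, \eqref{eq:hj} and (F1) allow us to compare powers of $\sigma$. We find that $P_sh_1=h_1-2ns$. We also find that, for $f\in V_j$, the function $P_sf-f$ is a polynomial in $s$ with coefficients in $V_{j-1}$. Thus $P_1-I$ maps $V_j$ to $V_{j-1}$, and its nullspace consists of harmonic functions. By (F4) and induction, $\dim V_j<\infty$.

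If $\nu(1)=0$, then $0\leq F_\sigma(\nu,\nu)=\sigma h_1(\nu,\nu)+O(\sigma^2)$. So, for fixed $o\in M$, the kernel $\frac12h_1(\delta_x-\delta_o,\delta_y-\delta_o)$ is positive semidefinite and of finite rank. It is harmonic in $x$. Write it as $\Phi(x)\cdot\Phi(y)$ with $N$ minimal. Since $h_1(x,x)=0$, this gives the formula for $h_1$, and $\Phi$ is Lipschitz by \eqref{eq:hj}.

Let $\phi(s,z)$ be smooth on $[0,t]\times\R^N$, with derivatives of polynomial growth. The chain rule, with cut-offs removed by (F1), gives
\begin{equation}\label{eq:Ito}
P_t[\phi(t,\Phi)]-\phi(0,\Phi)=\int_0^tP_s\big[\partial_s\phi(s,\Phi)+\tr\big(\Pi\,\nabla_z^2\phi(s,\Phi)\big)\big]\,ds .
\end{equation}
The choice $\phi=|z-\Phi(x)|^2$ yields $nt=\int_0^tP_s(\tr\Pi)(x)\,ds$. Hence $\tr\Pi=n$ at Lebesgue points.
\end{proof}

Let $\Pi_0\geq0$ be a constant matrix. Taking $\phi=\exp(i\zeta\cdot(z-\Phi(x))-(t-s)\Pi_0\zeta\cdot\zeta)$ in \eqref{eq:Ito}, we obtain
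\begin{equation}\label{eq:Levy}
\big|P_t[e^{i\zeta\cdot(\Phi-\Phi(x))}](x)-e^{-t\Pi_0\zeta\cdot\zeta}\big|\leq|\zeta|^2\int_0^tP_s|\Pi-\Pi_0|(x)\,ds .
\end{equation}
The following proposition is proved in Section~\ref{sec:poly}.

\begin{proposition}\label{prop:projection}
For almost every $x$, the matrix $\Pi(x)$ is an orthogonal projection of rank $n$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:entire}]
Fix a Lebesgue point $x$ of $\Pi$ at which Proposition~\ref{prop:projection} holds, and set
\[
G_\tau:=\frac{e^{-|\Phi-\Phi(x)|^2/4\tau}}{(4\pi\tau)^{n/2}},\qquad
H_\tau:=\frac{|(I-\Pi)(\Phi-\Phi(x))|^2}{4\tau^2}\,G_\tau,\qquad
\Theta(\tau):=\int G_\tau\,d\mu .
\]
Since $\Pi$ is a projection with trace $n$, formula \eqref{eq:Ito} gives
\begin{equation}\label{eq:Huisken}
G_{\tau+t}-P_tG_\tau=\int_0^tP_sH_{\tau+t-s}\,ds\geq0 .
\end{equation}
Thus $\int F_{1/4t}(x,\cdot)G_\tau\,d\mu=(4\pi t)^{n/2}P_tG_\tau(x)\leq1$. Letting $t\to\infty$, Fatou's lemma shows that $\Theta\leq1$. Integrating \eqref{eq:Huisken} over $M$ gives
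\[
\Theta(\tau+t)-\Theta(\tau)=\int_\tau^{\tau+t}\!\!\int H_s\,d\mu\,ds .
\]

By \eqref{eq:Levy}, the law of $(\Phi-\Phi(x))/\sqrt t$ under $p_t(x,\cdot)\mu$ tends, as $t\to0$, to the centred Gaussian with covariance $2\Pi(x)$. Since $F_\sigma\leq1$, for every $K>0$ we have
\[
\Theta(\tau)\geq(4\pi K\tau)^{n/2}P_{K\tau}G_\tau(x)\longrightarrow\Big(\frac K{1+K}\Big)^{n/2}\qquad\text{as }\tau\to0 .
\]
Therefore $\Theta\equiv1$ and $H_s=0$ almost everywhere. In other words, $\Phi(x)-\Phi(y)$ lies in the range of $\Pi(y)$ for almost all $(x,y)$. Fixing a suitable $y$, we see that $\Phi(M)$ lies in an affine $n$-plane. Hence $N=n$ and $\Pi=I$.

Now \eqref{eq:Levy} shows that $\Phi$ carries $p_t(x,\cdot)\mu$ exactly to the Euclidean Gaussian. Consequently $P_tG_t(x)=(8\pi t)^{-n/2}$. This number also equals $p_{2t}(x,x)$ and $\int G_t^2\,d\mu=(8\pi t)^{-n/2}\Theta(t/2)$. It follows that
\[
\|p_t(x,\cdot)-G_t\|_2^2=p_{2t}(x,x)-2P_tG_t(x)+\int G_t^2\,d\mu=0 .
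\]
By continuity, the formula for $F_\sigma$ holds everywhere, and $\Phi_*\mu$ is Lebesgue measure. The upper bound in (F1) shows that $\Phi$ is bi-Lipschitz. Its image is closed and dense, so it is onto.
\end{proof}

\section{Polynomials on Weak Tangents}\label{sec:poly}

In this section we prove Proposition~\ref{prop:projection}. Let $x$ be a Lebesgue point of $\Pi$, and let $\kappa_1,\dots,\kappa_k$ be the nonzero eigenvalues of $\Pi(x)$. Take a weak tangent with $x_l=x$ and $r_l\to0$. The maps $(\Phi-\Phi(x))/r_l$ converge to a harmonic map. By \eqref{eq:Ito}, its increments under the heat kernel have covariance $2t\Pi(x)$ at every point. After diagonalising $\Pi(x)$, we obtain an entire space with a harmonic Lipschitz map $\xi$ into $\R^k$ such that
\begin{equation}\label{eq:split}
\int(\xi(y)-\xi(x))^{\otimes2}p_t(x,y)\,d\mu(y)=2tI,\qquad -h_1(x,y)=\sum_i\kappa_i|\xi_i(x)-\xi_i(y)|^2
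\end{equation}
at all points. In particular, $\Gamma(\xi_i,\xi_j)=\delta_{ij}$.

We must show that $k=n$ and $\kappa_i=1$. From now on, $M$ denotes a space satisfying \eqref{eq:split}. This property passes to weak tangents with the same $\kappa_i$, so we are free to take further weak tangents.

\begin{lemma}\label{lem:lift}
There is $c_0>0$ such that $\sup_{y\in B(x,r)}v\cdot(\xi(y)-\xi(x))\geq c_0r$ for all $x$, $r$ and unit vectors $v$. Every unit speed segment starting at $\xi(x)$ lifts through $\xi$ to a $(2/c_0)$-Lipschitz curve starting at $x$.
\end{lemma}

\begin{proof}
Under $p_t(x,\cdot)\mu$, the function $Y=v\cdot(\xi-\xi(x))$ has mean $0$, variance $2t$ and fourth moment $O(t^2)$. So its positive part has mean at least $c\sqrt t$. By (F1), half of this comes from $B(x,K\sqrt t)$ when $K$ is large. This proves the first claim.

Given $z\in\R^k$, let $y$ minimise $|\xi(y)-z|+\frac{c_0}2d(x,y)$. The first claim forces $\xi(y)=z$, and then $d(x,y)\leq\frac2{c_0}|z-\xi(x)|$. Apply this along fine subdivisions of the segment, and use the Arzel\`a--Ascoli theorem.
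\end{proof}

We say that $f$ has \emph{derivative} $Xf=(X_1f,\dots,X_kf)$ if $Xf$ is locally bounded and
\[
f(y)-f(x)=Xf(x)\cdot(\xi(y)-\xi(x))+O(d(x,y)^2)
\]
uniformly on bounded sets. The derivative is unique by Lemma~\ref{lem:lift}. Along a Lipschitz curve $\gamma$ we have $(f\circ\gamma)'=Xf(\gamma)\cdot(\xi\circ\gamma)'$ almost everywhere.

Define the spaces of \emph{polynomials} by
\[
\cQ_{-1}=\{0\},\qquad\cQ_j=\{f\,;\,X_if\in\cQ_{j-1}\text{ for all }i\},\qquad\cQ=\bigcup_j\cQ_j .
\]
Then $\cQ_0$ consists of the constants, $\cQ_1$ consists of the affine functions of $\xi$, and each $\cQ_j$ is finite dimensional. For a word $\alpha$ of length $|\alpha|$, write $X^\alpha$ for the corresponding product of the $X_i$. These operators are not yet known to commute.

Integration along geodesics gives, for $q\in\cQ$ and $r=d(x,y)$,
\begin{equation}\label{eq:Taylor}
|q(y)-q(x)-Xq(x)\cdot(\xi(y)-\xi(x))|\leq Cr^2\max_{|\alpha|=2}\sup_{B(x,r)}|X^\alpha q| .
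\end{equation}
We also have, with constants independent of $x$ and $r$,
\begin{equation}\label{eq:Markov}
\sup_{B(x,r)}|q|\approx\sum_{|\alpha|\leq j}r^{|\alpha|}|X^\alpha q(x)|\qquad\forall q\in\cQ_j .
\end{equation}
The upper bound for $\sup|q|$ follows by integration. For the lower bound, use induction on $j$, and put $S_i=\max_{|\alpha|=i}r^i\sup_{B(x,r)}|X^\alpha q|$. The inductive hypothesis gives $S_2\leq CS_1\leq Cr\sup_{B(x,r/2)}|Xq|$. Applying Lemma~\ref{lem:lift} and \eqref{eq:Taylor} on balls of radius $\epsilon r$ gives $S_1\leq C\epsilon^{-1}S_0+C\epsilon S_2$. Hence $S_1\leq CS_0$, which completes the induction.

Write $\nu\perp\cQ_j$ when $\nu$ annihilates $\cQ_j$. We shall use the fact that a functional on a finite dimensional subspace of $C(B)$, where $B$ is a ball, is represented by some $\nu$ whose total variation equals its norm.

\begin{lemma}\label{lem:jets}
Let $j\geq1$, and let $f$ be continuous. Suppose that $|\nu(f)|\leq Cr^{j+1}\|\nu\|$ whenever $\nu\perp\cQ_j$ is supported in a ball of radius $r$. Then there are $T_x\in\cQ_j$ such that the functions $f_\alpha(x):=X^\alpha T_x(x)$ satisfy $f_\emptyset=f$ and
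\begin{equation}\label{eq:Whitney}
|f_\alpha(y)-X^\alpha T_x(y)|\leq Cd(x,y)^{j+1-|\alpha|}\qquad\forall|\alpha|\leq j .
\end{equation}
\end{lemma}

\begin{proof}
By duality, there is $q_{x,r}\in\cQ_j$ with $|f-q_{x,r}|\leq Cr^{j+1}$ on $B(x,r)$. By \eqref{eq:Markov},
\[
|X^\alpha(q_{x,r}-q_{x,r/2})(x)|\leq Cr^{j+1-|\alpha|}.
\]
So the $q_{x,r}$ converge, along dyadic $r\to0$, to some $T_x$ with $|f-T_x|\leq Cd(x,\cdot)^{j+1}$. Now apply \eqref{eq:Markov} to $T_y-T_x$ on $B(y,d(x,y))$.
\end{proof}

Consider the property
\begin{equation}\tag{$I_j$}
\nu\perp\cQ_j\quad\Longrightarrow\quad h_i(\nu,\nu)=0\quad\forall i\leq j .
\end{equation}
Property $(I_1)$ holds by \eqref{eq:split}. It has the following consequence.

\begin{lemma}\label{lem:Rademacher}
Let $f$ be Lipschitz. For almost every $x$, there is $v\in\R^k$ such that $f(y)-f(x)=v\cdot(\xi(y)-\xi(x))+o(d(x,y))$ as $y\to x$.
\end{lemma}

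\begin{proof}
First let $u=P_tu_0$ with $u_0\in L^2$. If $\nu\perp\cQ_1$ is supported in a ball of radius $r$, then $(I_1)$, \eqref{eq:hj} and the boundedness of $p_{2t}$ give
\[
|\nu(u)|^2\leq\|u_0\|_2^2\,p_{2t}(\nu,\nu)\leq Cr^4\|\nu\|^2 .
\]
So $u$ has a derivative by Lemma~\ref{lem:jets}. By (F2), $\Gamma(u,\xi_i)=X_iu$ and $\Gamma(u)=|Xu|^2$. Such functions are dense in $\Dom(\cE)$, so $\Gamma(u)=\sum_i\Gamma(u,\xi_i)^2$ for every $u$ that is locally in $\Dom(\cE)$.

Let $x$ be a Lebesgue point of $\Gamma(f,\xi)$, with value $v$. Then the average of $\Gamma(f-v\cdot\xi)$ over $B(x,r)$ tends to zero with $r$. The Poincar\'e inequality and the Lipschitz bound finish the proof.
\end{proof}

\begin{lemma}\label{lem:induction}
Some weak tangent of $M$ satisfies $(I_j)$ for all $j\geq1$.
\end{lemma}

\begin{proof}
We first show that $(I_j)$ passes to every weak tangent $M'=\lim M_l$. By \eqref{eq:Taylor} and \eqref{eq:Markov}, any sequence $q_l\in\cQ_j(M_l)$ that is bounded on the unit balls subconverges to an element of $\cQ_j(M')$. Given $\nu\perp\cQ_j(M')$, move its atoms to $M_l$. The resulting functionals on $\cQ_j(M_l)$ then have norms tending to zero. After corrections of vanishing total variation, supported in balls of a fixed radius, we obtain
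\begin{equation}\label{eq:approx}
\nu_l\perp\cQ_j(M_l)\qquad\text{with}\qquad\nu_l\to\nu .
\end{equation}
The rescaled kernels $h_i$ converge, so $(I_j)$ holds on $M'$.

Next, suppose that $M$ satisfies $(I_j)$. We construct a weak tangent that satisfies $(I_{j+1})$. On the measures $\nu\perp\cQ_j$, the form $h_{j+1}(\nu,\nu)$ is the leading coefficient of $F_\sigma(\nu,\nu)\geq0$, so it is nonnegative. It has finite rank by Lemma~\ref{lem:Phi}. Hence
\[
h_{j+1}(\nu,\nu)=\sum_{f\in\mathcal F}\nu(f)^2\qquad\forall\nu\perp\cQ_j ,
\]
where $\mathcal F$ is a finite set of continuous functions. By \eqref{eq:hj}, Lemma~\ref{lem:jets} applies to each $f\in\mathcal F$. When $|\alpha|=j$, the function $f_\alpha$ is Lipschitz by \eqref{eq:Whitney}. Choose a point $x_0$ at which Lemma~\ref{lem:Rademacher} holds for all of these functions.

Replacing $f$ by $f-T_{x_0}$ does not change $\nu(f)$, so we may assume that $|f_\alpha|\leq Cr^{j+1-|\alpha|}$ on $B(x_0,r)$ for all $r$. For $|\alpha|<j$ and $x,y\in B(x_0,r)$, the estimates \eqref{eq:Taylor} and \eqref{eq:Whitney} give
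\[
\Big|f_\alpha(y)-f_\alpha(x)-\sum_if_{i\alpha}(x)(\xi_i(y)-\xi_i(x))\Big|\leq Cr^{j-1-|\alpha|}d(x,y)^2 .
\]
Take a weak tangent $M'$ with $x_l=x_0$ and $r_l\to0$. The functions $r_l^{|\alpha|-j-1}f_\alpha$ converge to functions $\tilde f_\alpha$ with $X_i\tilde f_\alpha=\tilde f_{i\alpha}$ for $|\alpha|<j$. By the choice of $x_0$, we have $\tilde f_\alpha\in\cQ_1(M')$ for $|\alpha|=j$. So $\tilde f_\emptyset\in\cQ_{j+1}(M')$. If $\nu\perp\cQ_{j+1}(M')$ and $\nu_l$ is as in \eqref{eq:approx}, then on $M'$,
\[
h_{j+1}(\nu,\nu)=\lim_l\sum_{f\in\mathcal F}\nu_l(r_l^{-j-1}f)^2=\sum_{f\in\mathcal F}\nu(\tilde f_\emptyset)^2=0 .
\]
Thus $M'$ satisfies $(I_{j+1})$.

Iterating gives a sequence of spaces, each a weak tangent of its predecessor. A limit of this sequence is a weak tangent of all of them, so it satisfies every $(I_j)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:projection}]
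By Lemma~\ref{lem:induction}, we may assume $(I_j)$ for all $j$. This has two consequences.

First, $h_j(\cdot,y)\in\cQ_{2j}$. Indeed, if $\nu\perp\cQ_{2j}$, then
\[
|F_\sigma(\nu,\delta_y)|\leq F_\sigma(\nu,\nu)^{1/2}=O(\sigma^{j+1/2}),
\]
so $h_j(\nu,\delta_y)=0$.

Second, some $\cQ_J$ separates points. By (F1), there is $K$ such that $F_\sigma(x,y)\leq\frac12$ when $\sigma=K/d(x,y)^2$. Choose $J$ so that $\sum_{j>J}C^{j+1}K^j/j!<\frac12$. If $x\neq y$, then $h_j(x,y)\neq0$ for some $1\leq j\leq J$. By $(I_J)$, the measure $\delta_x-\delta_y$ does not annihilate $\cQ_J$.

Lift the segment from $\xi(x)$ to $\xi(x)+se_i$ by Lemma~\ref{lem:lift}, and call the endpoint $\phi_i^s(x)$. Then
\[
q\circ\phi_i^s=e^{sX_i}q\quad\forall q\in\cQ,\qquad d(x,\phi_i^s(x))\leq C|s| ,
\]
where the exponential series is finite on each $\cQ_j$. Hence every iterated group commutator of $e^{s_1X_{i_1}},\dots,e^{s_\ell X_{i_\ell}}$ is given by composition with a self-map of $M$. By the Baker--Campbell--Hausdorff formula, this commutator has the form
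\begin{equation}\label{eq:BCH}
\exp\big(s_1\cdots s_\ell\,Z+\text{longer brackets}\big),\qquad Z=[X_{i_1},[\dots,X_{i_\ell}]] .
\end{equation}
If $\ell>J$, it acts trivially on $\cQ_J$. The self-map is then the identity, so the commutator acts trivially on all of $\cQ$, and $Z=0$. Thus the $X_i$ generate a nilpotent Lie algebra.

Let $Z$ be a nonzero bracket of maximal length $\ell$, and suppose that $\ell\geq2$. Choose $x$ and $q_0\in\cQ$ with $Zq_0(x)\neq0$. Taking $|s_i|=|s|^{1/\ell}$ in \eqref{eq:BCH}, we obtain points $y(s)$, $s\in\R$, such that
\[
q(y(s))=(e^{sZ}q)(x)\quad\forall q\in\cQ,\qquad d(x,y(s))\leq C|s|^{1/\ell} .
\]
The function $h_j(y(s),x)$ is a polynomial in $s$, and it is bounded by $C^{j+1}|s|^{2j/\ell}/j!$ on $\R$. So it is a multiple of $s^{2j/\ell}$ if $2j/\ell$ is an integer, and it is zero otherwise. Consequently $\psi(s):=F_1(y(s),x)$ extends to an entire function with
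\[
\psi(0)=1,\qquad|\psi(s)|\leq Ce^{C|s|^{2/\ell}}\ \ \forall s\in\mathbb C,\qquad\psi(\sigma^{\ell/2}s)=F_\sigma(y(s),x)\ \ \forall s\in\R .
\]
We have $y(\pm s)\neq x$ for small $s>0$. Letting $\sigma\to\infty$, (F1) gives $|\psi(s)|\leq Ce^{-c|s|^{2/\ell}}$ on $\R$.

This is impossible. If $\ell>2$, then $\psi$ has order less than $1$ and is bounded on $\R$, so it is constant. If $\ell=2$, then its Fourier transform is real analytic, and compactly supported by the Paley--Wiener theorem, so $\psi=0$.

Therefore the $X_i$ commute. Since $\xi$ is onto, induction on $j$ and the Poincar\'e lemma show that every element of $\cQ_j$ is an ordinary polynomial in $\xi$. So $\xi$ is injective. By Lemma~\ref{lem:lift} it is a bi-Lipschitz bijection onto $\R^k$, and comparison of Hausdorff dimensions gives $k=n$.

Finally, \eqref{eq:Levy}, applied to $\xi$ with $\Pi=\Pi_0=I$, shows that
\[
F_\sigma(x,y)\,d\mu(y)=e^{-\sigma|\xi(x)-\xi(y)|^2}\,d\xi(y).
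\]
Comparing the coefficients of $1$ and $\sigma$ gives $-h_1(x,y)=|\xi(x)-\xi(y)|^2$. By \eqref{eq:split}, every $\kappa_i$ equals $1$.
\end{proof}

\section{Regularity}\label{sec:regularity}

We now assume the hypotheses of Theorem~\ref{thm:local}, with $R,T>2$. Fix $x_0\in U$ and a small ball $B_0\subset U$ centred at $x_0$, which we shrink when necessary.

By a \emph{blow-up} we mean a weak tangent with $x_l\in B_0$ and $r_l\to0$. The terms of \eqref{eq:localexp} with $j<0$, and the error term, disappear in the limit. So every blow-up is entire, and Theorem~\ref{thm:entire} identifies it with $\R^n$, with base point $0$.

Define $e:M\to L^2(M)$ by
\[
(v,e(x))=\big((I+L)^{-n-2}v\big)(x).
\]
The map $e$ is bounded. Writing $(I+L)^{-2n-4}$ as an integral of the semigroup and using (F1), we see that $\|e(x)-e(y)\|^2\leq Cd(x,y)^\theta$. By Lemma~\ref{lem:expansion}, there are bounded self-adjoint operators $S_j$ such that
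\begin{equation}\label{eq:Sj}
h_j(x,y)=(S_je(x),e(y))\qquad\forall x,y\in B_0 .
\end{equation}

\begin{lemma}\label{lem:biLip}
The map $e$ is bi-Lipschitz near $x_0$.
\end{lemma}

\begin{proof}
Write $d=d(x,y)$ and $\Omega=\|e(x)-e(y)\|^2$. Blow-ups at the scale $d$ show that $-h_1(x,y)\geq cd^2$ when $d$ is small. Since $h_1$ vanishes on the diagonal, \eqref{eq:Sj} gives $\Omega\geq cd^2$.

For the upper bound, let $\mathfrak m\geq0$ be the spectral measure of $\delta_x-\delta_y$ for $\sqrt L$. Thus $\int\psi\,d\mathfrak m=K(x,x)+K(y,y)-2K(x,y)$ when $K$ is the kernel of $\psi(\sqrt L)$. Fix an even $\varphi\geq0$ in $C_c^\infty(-\frac12,\frac12)$ with integral $1$, and put
\[
\omega(\ell):=\ell^n\int\hat\varphi(\ell\lambda)^2\,d\mathfrak m(\lambda),\qquad\text{where }\hat\varphi(\lambda)=\int\varphi(s)\cos(s\lambda)\,ds .
\]
We claim that
\begin{equation}\label{eq:omega}
\omega(\ell)\leq C(\Omega+d^2/\ell^2)\qquad\forall\ell\in(0,1].
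\end{equation}
Put $\ell'=2d/\beta$. Since $\omega$ is bounded, we may assume that $\ell\geq\ell'$. The relevant kernel is $\ell^{n-1}W((\varphi*\varphi)(s/\ell))$. At the three pairs of points concerned, the lacuna allows us to multiply the test function by $\chi(s/\ell')$. Expand the even function $\varphi*\varphi$ to order $2m$, and apply \eqref{eq:W} at the scale $\ell'$ to the remainder. The kernel becomes
\[
\sum_{j=-m}^0c_j\ell^{-2j}h_j+O(d^2/\ell^2)
\]
for fixed constants $c_j$. Now \eqref{eq:Sj} gives \eqref{eq:omega}.

Since $\hat\varphi\geq\frac12$ on $[0,1]$, it follows that $\mathfrak m([0,\lambda])\leq C\lambda^{n+2}(\Omega+d^2)$ for $\lambda\geq1$. Let $f=(v,e)$ with $\|v\|=1$, and write $f=f_1+f_2$ with $f_1=\hat\varphi(\ell\sqrt L)f$. As $|1-\hat\varphi(\lambda)|\leq\lambda^2$, we have
\[
|f_2(x)-f_2(y)|^2\leq\ell^4\int\lambda^4(1+\lambda^2)^{-2n-4}\,d\mathfrak m\leq C\ell^4(\Omega+d^2).
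\]
By (F3), the kernel of $\hat\varphi(\ell\sqrt L)$ has integral $1$ and is supported within distance $\ell$ of the diagonal. So, for $d\leq\ell$,
\[
|f_1(x)-f_1(y)|^2\leq\ell^{-n}\omega(\ell)\int_{B(x,2\ell)}|f-f(x)|^2\,d\mu\leq C\ell^\theta\omega(\ell).
\]
Taking the supremum over $v$ gives $\Omega\leq C\ell^\theta(\Omega+d^2/\ell^2)$. A small fixed $\ell$ yields $\Omega\leq Cd^2$.
\end{proof}

We shrink $B_0$ so that $e$ is bi-Lipschitz on a neighbourhood of it.

\begin{lemma}\label{lem:linear}
Along a blow-up, let $f_l=(v_l,e-e(x_l))$. Suppose that $r_l^2\|v_l\|\to0$ and $|f_l|\leq C(1+d(x_l,\cdot)/r_l)^{3/2}$. Then a subsequence of $f_l$ converges locally uniformly to a linear function on $\R^n$.
\end{lemma}

\begin{proof}
We have $\|Lf_l\|_\infty\leq C\|v_l\|$, so $P_{tr_l^2}f_l-f_l\to0$ uniformly for each $t>0$. By (F1), the functions $P_{r_l^2}f_l$ are locally equicontinuous in the rescaled spaces. The limit is therefore harmonic on $\R^n$. It has subquadratic growth and vanishes at $0$, so it is linear.
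\end{proof}

Taking $\|v_l\|=1/r_l$ gives the following consequence. If $z_l\to z$ and $y_{i,l}\to y_i$ along a blow-up, and $z=\sum_ia_iy_i$, then
\begin{equation}\label{eq:affine}
\Big\|e(z_l)-e(x_l)-\sum_ia_i\big(e(y_{i,l})-e(x_l)\big)\Big\|=o(r_l).
\end{equation}

\begin{lemma}\label{lem:chart}
There are $u_1,\dots,u_n\in\bigcap_k\Dom(L^k)$ such that $u=(u_1,\dots,u_n)$ is a bi-Lipschitz map from a neighbourhood of $x_0$ onto an open subset of $\R^n$, and $e\circ u^{-1}$ is of class $C^{1,1/2}$.
\end{lemma}

\begin{proof}
There are $c,r_0>0$ such that, for $x\in B_0$ and $r\leq r_0$, we can choose $y_1,\dots,y_n\in B(x,r)$ with
\begin{equation}\label{eq:simplex}
\Big\|\sum_ia_i\big(e(y_i)-e(x)\big)\Big\|\geq cr|a|\qquad\forall a\in\R^n .
\end{equation}
Otherwise, take a blow-up along a sequence of failures, and choose points that converge to a small multiple of the standard basis. Then \eqref{eq:affine} contradicts Lemma~\ref{lem:biLip}. Conversely, \eqref{eq:affine} shows that points satisfying \eqref{eq:simplex} converge to a basis in every blow-up.

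Let $\Lambda(x,r)$ be the orthogonal projection onto the span of the vectors $e(y_i)-e(x)$, and define the \emph{excess}
\[
E(x,r):=\sup_{y\in B(x,r)}\|(I-\Lambda(x,r))(e(y)-e(x))\| .
\]
The projections all have rank $n$, so \eqref{eq:simplex} implies that
\begin{equation}\label{eq:tilt}
\|\Lambda(x,r)-\Lambda(x',r')\|\leq CE(x,r)/r\qquad\text{if }B(x',r')\subset B(x,r)\text{ and }r'\geq r/4 .
\end{equation}

We claim that $E(x,r)\leq Cr^{3/2}$ for $r\in2^{-\mathbb N}r_0$. If not, then there are $x_l$ and dyadic $r_l\to0$ such that
\[
A_l:=E(x_l,r_l)r_l^{-3/2}\to\infty,\qquad E(x_l,r)\leq A_lr^{3/2}\ \text{ for all dyadic }r\in[r_l,r_0].
\]
Summing \eqref{eq:tilt} over these scales, and using the boundedness of $e$ beyond $r_0$, we obtain
\[
\|(I-\Lambda(x_l,r_l))(e(y)-e(x_l))\|\leq CA_l\big(r_l+d(x_l,y)\big)^{3/2}\qquad\forall y\in M .
\]
Choose $v_l$ in the nullspace of $\Lambda(x_l,r_l)$, with norm $1/E(x_l,r_l)$, so that $f_l=(v_l,e-e(x_l))$ takes the value $1$ somewhere in $B(x_l,r_l)$. Lemma~\ref{lem:linear} applies. The limit is a nonzero linear function that vanishes on a basis. This contradiction proves the claim.

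By \eqref{eq:tilt}, the limit $\Lambda(x)=\lim_{r\to0}\Lambda(x,r)$ exists, and
\[
\|\Lambda(x)-\Lambda(y)\|\leq Cd(x,y)^{1/2},\qquad\|(I-\Lambda(x))(e(y)-e(x))\|\leq Cd(x,y)^{3/2}.
\]
Let $v_1,\dots,v_n$ be an orthonormal basis of the range of $\Lambda(x_0)$, and put $u_i=(v_i,e)$. These estimates and Lemma~\ref{lem:biLip} show that $u$ is bi-Lipschitz on an open neighbourhood $V$ of $x_0$.

The set $u(V)$ is open. Otherwise, there would be an open ball in $\R^n$ whose boundary contains a point $u(y)$, with $y\in V$, and which misses the image of a neighbourhood of $y$. In a blow-up at $y$, the rescalings of $u$ converge to an injective linear map of $\R^n$, by Lemma~\ref{lem:linear}. Its image would omit a half-space, which is absurd.

The same estimates now show that $e\circ u^{-1}$ is $C^{1,1/2}$. Its derivative at $u(x)$ is the inverse of the restriction of $\Lambda(x_0)$ to the range of $\Lambda(x)$. By the inverse function theorem, we may finally replace each $v_i$ with $P_sv_i$ for a small $s>0$.
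\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
In the chart $u$, define
\begin{equation}\label{eq:g}
w:=(S_0e,e)^{-1},\qquad g_{ab}:=\tfrac12w\,(S_1\partial_ae,\partial_be).
\end{equation}
Here $(S_0e(x),e(x))=h_0(x,x)$ is bounded below, by (F1) and \eqref{eq:localexp}. By \eqref{eq:Sj},
\[
-\frac{h_1(x,y)}{h_0(x,x)}=g_x\big(u(y)-u(x),u(y)-u(x)\big)+o(d(x,y)^2).
\]
Consider any blow-up at $x$, in the linear coordinates obtained by rescaling $u$. By Theorem~\ref{thm:entire}, $g_x$ is positive definite, the limit measure is $w(x)\sqrt{\det g_x}\,du$, and the limit heat kernel is Gaussian with covariance $2tg_x^{-1}$.

The measure $u_*\mu$ is comparable to Lebesgue measure, so differentiation gives $d\mu=w\,d\mathrm{vol}_g$. Also, (F2) gives $\Gamma(u_a,u_b)=g^{ab}$. By the chain rule, $\Gamma(f)=|df|_g^2$ when $f$ is $C^1$ in the chart, and this includes the core $\Dom(L^{n+2})$. When $f$ is $C^2$, we have, in the weak sense,
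\begin{equation}\label{eq:nondiv}
Lf=-\sum_{a,b}g^{ab}\partial_a\partial_bf+\sum_a(Lu_a)\partial_af .
\end{equation}

We prove by induction that every function in $\Dom(L^{n+1+k})$ is $C^{k,1/2}_{\mathrm{loc}}$ in the chart. The case $k=1$ is Lemma~\ref{lem:chart}. Assume the statement for $k$, and define $e_k$ in the same way as $e$, with the power $n+1+k$. By the uniform boundedness principle, $e_k$ is $C^{k,1/2}_{\mathrm{loc}}$ as an $L^2$-valued map. Formulas \eqref{eq:Sj} and \eqref{eq:g} also hold with $e_k$ and other bounded operators. Hence $w\in C^{k,1/2}_{\mathrm{loc}}$, and the coefficients of \eqref{eq:nondiv} are in $C^{k-1,1/2}_{\mathrm{loc}}$.

Let $f\in\Dom(L^{n+2+k})$. On a small coordinate ball, solve the Dirichlet problem for the operator in \eqref{eq:nondiv}, with right-hand side $Lf$ and boundary values $f$. By Schauder theory~\cite[Theorems 6.13 and 6.17]{GT}, there is a solution in $C^{k+1,1/2}_{\mathrm{loc}}$ that is continuous up to the boundary. It is a weak solution, so it equals $f$ by the weak maximum principle. This completes the induction.

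Thus $g$ and $w$ are smooth. The charts are smoothly compatible, because their components lie in $\bigcap_k\Dom(L^k)$.

It remains to enlarge the lacuna. Tataru's theorem~\cite{Tat,LL} applies to wave equations with smooth time-independent coefficients. It states that a solution which vanishes on $(s_1,s_2)\times V$, with $V$ open, also vanishes at $(s,x)$ when $d(x,V)<\min\{s-s_1,s_2-s\}$.

Choose $T'<T/2$ with $B(x_0,4T')\subset U$. Let $y\in B(x_0,T')$, and let $f$ be smooth and supported in $B(y,\epsilon)$. By \eqref{eq:lacuna}, $\cos(s\sqrt L)f$ vanishes on $B(y,\epsilon)$ for $2\epsilon/\beta<s<2T'$. It therefore vanishes at $x$ whenever $d(x,y)<s-2\epsilon/\beta$ and $s<T'$. Using partitions of unity and letting $\epsilon\to0$, we obtain \eqref{eq:lacuna} near $x_0$ with $\beta=1$ and $T=T'$.
\end{proof}

\section{Some Special Cases}\label{sec:special}

\noindent\textbf{Case I.}\quad Let $M=\R^n$, $d\mu=a^{-1}dx$ and $\cE(f)=\int A\nabla f\cdot\nabla f\,dx$. Then $L=-a\Div A\nabla$, the intrinsic metric is comparable to the Euclidean one, and $M$ is globally $n$-regular.

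\begin{proof}[Proof of Theorem~\ref{thm:Rn}]
Assume (1). Dividing the set $F$ into small pieces, we obtain \eqref{eq:lacuna} globally, with a different $\beta$. By Theorem~\ref{thm:global}, $n$ is odd, and there is a bi-Lipschitz homeomorphism $\Phi$ with $\Phi_*\mu=c\,dz$ and $\Gamma(\Phi_i,\Phi_j)=\delta_{ij}$. These identities say that $a^{-1}=c|\det D\Phi|$ and $a\,D\Phi\,A\,D\Phi^T=I$, which is (2).

Conversely, (2) and the classical Huygens' principle give (1), with $1/\beta$ equal to the Lipschitz constant of $\Phi$. If $A$ is scalar, then $\Phi$ is $1$-quasiconformal. For $n\geq3$, it is then a similarity by Liouville's theorem~\cite{Res}, so $a$ and $A$ are constant.
\end{proof}

\noindent\textbf{Case II.}\quad Consider the first order system $BD$ of~\cite{MM}, where
\[
B=\begin{bmatrix}a&0\\0&A\end{bmatrix},\qquad D=\begin{bmatrix}0&-\Div\\ \nabla&0\end{bmatrix}.
\]
The first diagonal entry of $e^{itBD}$ is $\cos(t\sqrt L)$. This entry has finite propagation speed for every such $B$. By Theorem~\ref{thm:Rn}, it has a global lacuna only when $n$ is odd and $BD$ is obtained from $D$ by a bi-Lipschitz change of variables and a constant rescaling of one component. Our proof uses the positivity of the heat kernel, so it does not cover the complex Hermitian coefficients allowed in~\cite{MM}.

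\medskip
\noindent\textbf{Case III.}\quad A Carnot group with a sub-Laplacian is globally $n$-regular, where $n$ is its homogeneous dimension. If the group is not abelian, then $n$ exceeds the topological dimension. By Theorem~\ref{thm:local}, there is then no lacuna on any open set.

This example shows that the cone in \eqref{eq:lacuna} cannot be shrunk to its axis. On the product of the first Heisenberg group with $\R$, we have $p_t(x,x)=ct^{-5/2}$. The wave kernel on the diagonal is therefore a multiple of $\delta^{(4)}(s)$, and it vanishes for all $s\neq0$.

\end{document}
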